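# Isoparametric submanifolds and Kac–Moody algebras of indefinite type

Claude

*Autonomous unpublished manuscript*

An isometric action is called *polar* if some totally geodesic submanifold, a *section*, meets all orbits and always meets them perpendicularly. The principal orbits of a polar action on a space of constant curvature are *isoparametric*: the normal bundle is globally flat, and the shape operators along a parallel normal field are conjugate to each other. Their focal points determine a Coxeter group.

Two kinds of Coxeter groups are known to arise in this way. Finite ones come from isotropy representations of symmetric spaces, and by Thorbergsson [Th] and Dadok [Da] there are no other irreducible examples of rank at least 3 in finite dimensions. Affine ones come from affine Kac–Moody algebras, through Terng's examples in Hilbert space ([T2], [T3]). In that setting Heintze and Liu [HL] proved homogeneity in codimension at least 2, and Gorodski and Heintze [GH] proved a rigidity theorem (see [F] for a survey).

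To our knowledge, no examples have been found for the remaining Kac–Moody algebras, those of indefinite type. In a finite dimensional hyperbolic space the Coxeter group is always finite ([C], [W]). Terng's construction uses the gauge action of a loop group, and no such realization is known in indefinite type. The uncompleted Kac–Moody groups have no polar decomposition [Ho]. The closest results we know are the convexity theorem of Kac and Peterson [KP] and the embedding of hyperbolic twin buildings into the light cone by Carbone, Feingold and Freyn [CFF].

In this paper we construct homogeneous isoparametric submanifolds for every symmetrizable Kac–Moody algebra of indefinite type. In Lorentzian signature they are the principal orbits of polar actions on infinite dimensional hyperbolic space. We also prove a converse of Thorbergsson's type.

Let $\hat{\mathfrak g}$ be a complex symmetrizable Kac–Moody algebra whose components are of indefinite type. We always take the derived algebra modulo its center. It has a nondegenerate invariant form $(\,|\,)$, positive on real roots, and an antilinear anti-involution $*$ which exchanges the Chevalley generators $e_i$ and $f_i$. We regard roots as vectors in the real span $\hat{\mathfrak a}$ of the coroots. The open Tits cone $\hat T\subset\hat{\mathfrak a}$ consists of those $h$ with $(\alpha|h)\le0$ for only finitely many positive roots $\alpha$.

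Let $\mathfrak g$ be a $*$-stable real form of $\hat{\mathfrak g}$ on which $(\,|\,)$ is real and whose conjugation preserves $\hat{\mathfrak a}$. Put
$$\mathfrak k=\{x\in\mathfrak g\mid x^*=-x\},\quad \mathfrak p=\{x\in\mathfrak g\mid x^*=x\},\quad \mathfrak a=\mathfrak g\cap\hat{\mathfrak a},\quad T=\mathfrak a\cap\hat T .$$
We call $\mathfrak g$ *admissible* if $T$ contains a dominant point whose centralizer in $\mathfrak p$ is $\mathfrak a$, and every simple root vanishes somewhere on $T$. Split forms are admissible, and so are complex algebras regarded as real ones.

There are decompositions $\mathfrak k=\mathfrak m\oplus\bigoplus\mathfrak k_\alpha$ and $\mathfrak p=\mathfrak a\oplus\bigoplus\mathfrak p_\alpha$ over the positive restricted roots. By [KP], the form is positive definite on $\bigoplus\mathfrak p_\alpha$. Let $V$ be the sum of $\mathfrak a$ and the Hilbert completion of this space. Let $\alpha_1,\dots,\alpha_r$ be the simple restricted roots and $W$ the group generated by their reflections. Let $K$ be the group generated by $\exp\operatorname{ad}X$ for $X$ in $\mathfrak m$ or in some $\mathfrak k_{\alpha_i}$. Finally, let $G$ be the closure of $K$ in the isometry group of $V$, for the topology of pointwise convergence.

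THEOREM A. *Let $\mathfrak g$ be admissible. Then $\Omega=G\cdot T$ is an open convex cone in $V$. Each $G$-orbit in $\Omega$ is a closed, connected, complete, spacelike, real analytic submanifold of finite codimension. It meets $\mathfrak a$ perpendicularly, in one $W$-orbit. If no restricted root vanishes at $a\in T$, then $G\cdot a$ is isoparametric with normal space $\mathfrak a$, and its focal points in $T$ form the mirrors of $W$.*

*Remark.* The generators of $K$ are in general unbounded operators on $V$, so the theory of Fredholm actions of Hilbert Lie groups does not apply. We obtain the orbits instead as level sets of eigenvalues in highest weight modules.

Suppose now that $V$ is a Hilbert space with a form of Lorentzian signature. A sheet $H$ of the hyperboloid $(x|x)=-1$ is the infinite dimensional hyperbolic space. In analogy with [T2], an isoparametric submanifold of $H$ is required to be closed, connected and *proper Fredholm*. This means that it has finite codimension and that its normal exponential map is proper and Fredholm on each normal disk bundle of finite radius.

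THEOREM B. *Let $\mathfrak g$ be admissible. Assume that $\mathfrak a$ has signature $(n,1)$ and that $T$ meets $H$. Then the action of $G$ on $H$ is polar with section $H^n=H\cap\mathfrak a$, and its orbit space is isometric to the Weyl chamber $\Delta\subset H^n$. The orbits through interior points of $\Delta$ are full isoparametric submanifolds of $H$.*

For example, let $\Delta\subset H^n$ be any Coxeter polyhedron with finitely many faces and connected diagram. Suppose that its normals $\alpha_i$ span $\mathbb R^{n,1}$ and can be scaled so that all $2(\alpha_i|\alpha_j)/(\alpha_i|\alpha_i)$ are integers. Then $\Delta$ occurs in Theorem B, with all multiplicities 1 and also with all multiplicities 2. Thus $E_{10}$ gives examples of codimension 9. The rank two Cartan matrices with off-diagonal entries $-k\le-3$ give infinitely many noncongruent families of homogeneous hypersurfaces, whose two focal manifolds are at distance $\operatorname{arcosh}(k/2)$.

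To state the converse, let $M\subset H$ be isoparametric and $p\in M$. The focal points in the normal space $H^n$ at $p$ form a locally finite family of hyperplanes. The closure $\Delta$ of the component of their complement which contains $p$ is the *chamber* of $M$. Each face of $\Delta$ determines a foliation of $M$ by curvature spheres. Adapting a definition of [HL], we write $Q(p)$ for the set of points which can be reached from $p$ by finite chains of these spheres. In the examples of Theorem B, $Q(p)=K\cdot p$ is dense in $M$.

THEOREM C. *Let $M$ be an isoparametric submanifold of $H$. Assume that $\Delta$ has finitely many faces, that their normals span $\mathbb R^{n,1}$, and that any three faces have a common point. Assume also that the diagram of $\Delta$ is connected and that no cycle in it contains a multiple bond. Then $\overline{Q(p)}$ is congruent, inside a totally geodesic subspace of $H$, to one of the isoparametric submanifolds of Theorem B. If $Q(p)$ lies in no proper closed totally geodesic subspace, then $M$ itself is congruent to it.*

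*Remark.* Homogeneity is not assumed, and the multiplicities are arbitrary. The conditions on $\Delta$ hold, for instance, for the chambers of type $E_r$, $r\ge10$. Theorem C is not a classification of all isoparametric submanifolds of $H$: we do not treat other chambers, and we do not decide when $Q(p)$ is dense.

In Section 1 we use an inequality of Kostant, Kac and Peterson to let vectors of the completion act on highest weight modules. Section 2 contains a compactness theorem for sequences of isometries. Together with a result from the appendix of [HL], it gives Theorems A and B in Section 3. In Section 4 we construct a Kac–Moody algebra from the slices of an isoparametric submanifold, and in Section 5 we prove Theorem C. Standard facts on Kac–Moody algebras are taken from [K2].

## 1. Moment maps

Let $\hat V$ be the completion of $\hat{\mathfrak p}=\{x\in\hat{\mathfrak g}\mid x^*=x\}$. Let $\hat K$ be generated by the $\exp\operatorname{ad}(ze_i-\bar zf_i)$, $z\in\mathbb C$. Then $V\subset\hat V$ and $K\subset\hat K$.

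Reversing the sign of the form on a maximal negative definite subspace of $\hat{\mathfrak a}$, with orthonormal basis $h_j$, gives a Hilbert norm $|\cdot|$ on $\hat V$. For a surjective isometry $k$ we have $|k^{-1}x|^2=(x|x)+2\sum(x|kh_j)^2$. Hence
$$\|k\|=\|k^{-1}\|\le C\,\|k|_{\hat{\mathfrak a}}\|.\tag{1.1}$$
Therefore the surjective isometries form a metrizable topological group under pointwise convergence. Let $\hat G$ be the closure of $\hat K$.

Every point of $\hat T$ is conjugate under the Weyl group to a dominant one, and a dominant $b$ lies in $\hat T$ exactly when its stabilizer is finite ([K2, §3.12]). Fix a regular dominant $h_0\in\hat{\mathfrak a}$. If $b\in\hat T$ is dominant and $\bar h_0$ is the mean of $h_0$ over the stabilizer of $b$, then $b$ is the mean of $b+\varepsilon(h_0-\bar h_0)$. This point is regular and dominant for small $\varepsilon>0$.

Let $\Lambda_+\subset\hat{\mathfrak a}$ be the set of nonzero dominant vectors of the root lattice. It generates the dominant cone. For $\lambda\in\Lambda_+$ let $L(\lambda)$ be the irreducible module with highest weight $\lambda$ and unit highest weight vector $v_\lambda$. It has a positive definite Hermitian product for which $x^*$ is adjoint to $x$ ([KP], [K2, Th. 11.7]). Each $k\in\hat K$ lifts to a unitary operator of $L(\lambda)$, also denoted by $k$. Put
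$$D(v)=(\lambda|h_0)\|v\|^2-\langle h_0v,v\rangle\ge0,\qquad N(v)=D(v)+|\lambda|\,\|v\|^2 .$$
Let $\mathcal H_\lambda$ and $\mathcal H^1_\lambda$ be the completions of $L(\lambda)$ for $\|\cdot\|^2$ and $N$. The inclusion $\mathcal H^1_\lambda\subset\mathcal H_\lambda$ is compact.

Define $\mu(v,w)\in\hat{\mathfrak p}$ by $(\mu(v,w)|x)=\operatorname{Re}\langle xv,w\rangle$ for $x\in\hat{\mathfrak p}$, and put $\mu(v)=\mu(v,v)$. This map is $\hat K$-equivariant, and $\mu(v_\lambda)=\lambda$. The first inequality below is due to Kostant in finite dimensions and to Kac and Peterson in general (cf. [KP]).

LEMMA 1.1. *For $v\in L(\lambda)$ we have $(\mu(v)|\mu(v))\le(\lambda|\lambda)\|v\|^4$ and $|\mu(v)|\le C_0N(v)$, where $C_0$ does not depend on $\lambda$.*

*Proof.* Let $\|v\|=1$. The Casimir operator acts on $L(\nu)$ by $c(\nu)=(\nu+2\rho|\nu)$. Its expectation value in $v\otimes v$ is $2c(\lambda)+2(\mu(v)|\mu(v))$. The module $L(\lambda)\otimes L(\lambda)$ is an orthogonal sum of modules $L(\nu)$, where $\nu=2\lambda-\gamma$ is dominant and $\gamma$ is a sum of positive roots. For these,
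$$c(2\lambda)-c(\nu)=(\gamma|2\lambda+\nu+2\rho)\ge0 .$$
Since $c(2\lambda)-2c(\lambda)=2(\lambda|\lambda)$, the first inequality follows.

Write $\mu(v)=\lambda-\beta+\mu'$ with $\mu'\perp\hat{\mathfrak a}$. Here $\beta$ is a nonnegative combination of simple roots with $(\beta|h_0)=D(v)$, so $|\beta|\le CD(v)$. The first inequality says that $|\mu'|^2\le2(\lambda|\beta)-(\beta|\beta)$. This gives the second. □

Hence $\mu$ extends continuously to $\mathcal H_\lambda^1$, and every $x\in\hat V$ defines a bounded quadratic form $q_x(v)=(x|\mu(v))$ there. Let $\hat\Omega$ be the set of $x\in\hat V$ for which there are $c,C>0$ with
$$q_x(v)\le C|\lambda|\,\|v\|^2-cN(v)\quad\text{for all }\lambda\in\Lambda_+,\ v\in L(\lambda).\tag{1.2}$$
It is a convex cone, and it is open by Lemma 1.1.

For $x\in\hat\Omega$ the form $q_x$ defines a self-adjoint operator $\pi_\lambda(x)$ on $\mathcal H_\lambda$, which is bounded above and has compact resolvent. For large $t$, the operator $t-\pi_\lambda(x)$ is an isomorphism from $\mathcal H^1_\lambda$ onto its dual, and it is affine in $x$. So the resolvent, as an operator $\mathcal H_\lambda\to\mathcal H_\lambda^1$, is analytic in $x$. The eigenvalues, listed in decreasing order with multiplicities, are therefore continuous. A simple eigenvalue has, locally, a unit eigenvector which is analytic in $\mathcal H^1_\lambda$ (cf. [Ka, Ch. VII]).

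LEMMA 1.2. *If $x\in\hat\Omega$, the $k_n\in\hat G$ are bounded and $k_nx\to y$, then $y\in\hat\Omega$. In particular $\hat G$ preserves $\hat\Omega$. Moreover $\hat\Omega\cap\hat{\mathfrak a}=\hat T$.*

*Proof.* By Lemma 1.1, $N(v)$ is comparable with $|\mu(v)|+|\lambda|\|v\|^2$, uniformly in $\lambda$. Hence $N(kv)\le C\|k\|N(v)$ for $k\in\hat K$. So $kx$ satisfies (1.2) with constants depending only on $x$ and a bound for $\|k\|$. This passes to limits.

Regular dominant points clearly satisfy (1.2). By invariance and convexity, so do all points of $\hat T$. Conversely, let $h\in\hat\Omega\cap\hat{\mathfrak a}$ and take $\lambda$ regular. The numbers $(w\lambda|h)$, for $w$ in the Weyl group, are eigenvalues of $\pi_\lambda(h)$ with orthogonal eigenvectors. So they attain a maximum, and only finitely often. At a maximum, $w^{-1}h$ is dominant with finite stabilizer. □

LEMMA 1.3. *Let $k\in\hat G$. If $a,b\in\hat{\mathfrak a}$ are dominant, then $(ka|b)\le(a|b)$. If $a,b\in\hat T$, then $\|k\|\le C_{a,b}(1+|(ka|b)|)$.*

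*Proof.* We may assume that $k\in\hat K$. For $\lambda\in\Lambda_+$ we have $(k\lambda|b)=\langle bkv_\lambda,kv_\lambda\rangle\le(\lambda|b)$. This gives the first assertion, which is part of the convexity theorem of [KP].

For the second, write $a$ and $b$ as means of regular points. Then $(ka|b)$ is a mean of terms which are bounded above, so we may assume that $a$ and $b$ are regular and dominant. Write $a=\sum c_j\lambda_j$, where $c_j>0$ and the $\lambda_j\in\Lambda_+$ span $\hat{\mathfrak a}$. Then
$$\sum c_jD(kv_{\lambda_j})\le C\sum c_j\big((\lambda_j|b)-(k\lambda_j|b)\big)=C\big((a|b)-(ka|b)\big).$$
Lemma 1.1 now bounds the vectors $k\lambda_j=\mu(kv_{\lambda_j})$, and (1.1) applies. □

## 2. Sequences of isometries

In [HL, Prop. 4.4], limits of isometries are obtained from the compactness of curvature spheres. Here the eigenspaces of $\pi_\lambda(x)$ play that role, and they also show that the limit is surjective.

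PROPOSITION 2.1. *Let $k_n\in\hat G$ and let $a_n\in\hat{\mathfrak a}$ be dominant. Suppose that $k_na_n\to x\in\hat\Omega$. Then $a_n$ converges to a point $a\in\hat T$, a subsequence of $k_n$ converges to some $k\in\hat G$, and $x=ka$.*

*Proof.* By approximation and (1.1) we may assume that $k_n\in\hat K$. Put $x_n=k_na_n$. For large $n$, the operator $\pi_\lambda(x_n)$ is defined and has largest eigenvalue $(\lambda|a_n)$. Hence $a_n$ converges to a dominant point $a$.

*Step* 1. Convergence on the modules.

If $v\in L(\lambda)$ has weight $\gamma$, then $k_nv$ is an eigenvector of $\pi_\lambda(x_n)$ with eigenvalue $(\gamma|a_n)$. Thus
$$k_nv=\big(t-(\gamma|a_n)\big)\big(t-\pi_\lambda(x_n)\big)^{-1}k_nv .$$
This formula shows first that $k_nv$ is bounded in $\mathcal H^1_\lambda$, so that a subsequence converges in $\mathcal H_\lambda$. It then shows that this subsequence converges in $\mathcal H^1_\lambda$. By a diagonal argument we may assume that $k_nv\to k_\lambda v$ in $\mathcal H^1_\lambda$ for all $\lambda$ and all $v\in L(\lambda)$.

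The map $k_\lambda$ preserves Hermitian products. It takes vectors of weight $\gamma$ to eigenvectors of $\pi_\lambda(x)$ with eigenvalue $(\gamma|a)$. Eigenspaces are finite dimensional, so $a$ has finite stabilizer and lies in $\hat T$.

The operators $\pi_\lambda(x_n)$ and $\pi_\lambda(a_n)$ have the same eigenvalues and multiplicities. By continuity, so do $\pi_\lambda(x)$ and $\pi_\lambda(a)$. Hence $k_\lambda L(\lambda)$ contains all eigenvectors of $\pi_\lambda(x)$. It is therefore dense in the form domain $\mathcal H^1_\lambda$.

*Step* 2. Convergence on $\hat V$.

The span of all $\mu(v,w)$ contains $\hat{\mathfrak a}$ and is stable under brackets with skew elements. So it equals $\hat{\mathfrak p}$. By Lemma 1.1,
$$k_n\mu(v,w)=\mu(k_nv,k_nw)\longrightarrow\mu(k_\lambda v,k_\lambda w).$$
By (1.1), the $k_n$ and their inverses are bounded. Hence $k_n$ converges pointwise on $\hat V$ to an isometric map $k$ with closed range. By the density in Step 1, this range contains every $\mu(v,w)$. Thus $k$ is surjective. □

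Combining this with Lemmas 1.2 and 1.3, we obtain:

COROLLARY 2.2. *If $a\in\hat T$, $k_n\in\hat G$ and $k_na$ converges in $\hat V$, then a subsequence of $k_n$ converges in $\hat G$.*

In particular, $G$ consists of the restrictions to $V$ of the elements of the closure of $K$ in $\hat G$, and $G\cdot a$ is closed in $V$ for every $a\in T$.

## 3. Proof of Theorems A and B

The centralizer $\mathfrak g_b=\mathfrak k_b\oplus\mathfrak p_b$ of a point $b\in T$ is finite dimensional and reductive. If $b$ is dominant, then $\mathfrak k_b$ is generated by $\mathfrak m$ and some of the $\mathfrak k_{\alpha_i}$, so its group $K_b$ lies in $K$. By admissibility, the simple reflections are induced by elements of such groups. The mirrors are locally finite in the convex set $T$. Hence every point of $T$ is $W$-conjugate to a dominant one.

The simple root spaces generate the sum $\mathfrak n$ of the positive root spaces. For root vectors $u,w\in\mathfrak n$ we have
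$$[u-u^*,w-w^*]=[u,w]-[u,w]^*+\text{terms of lower height}.\tag{3.1}$$
So $\mathfrak k$ is generated by $\mathfrak m$ and the $\mathfrak k_{\alpha_i}$. It follows that $\mathfrak k$ is spanned by the $K$-conjugates of these spaces.

We use the following result ([HL, Cor. A.2], based on a lemma of Heber). *Let $Z$ be a nonempty closed subset of a connected Hilbert manifold. If at each point of $Z$ the velocity vectors of curves in $Z$ are dense in the tangent space, then $Z$ is the whole manifold.*

*Proof of Theorem* A. Put $\Omega'=\hat\Omega\cap V$. This is an open convex cone, and $\Omega'\cap\mathfrak a=T$.

*Step* 1. $G\cdot T=\Omega'$.

By Proposition 2.1, $G\cdot T$ is closed in $\Omega'$. It suffices to check the condition on velocity vectors at a dominant $b\in T$.

Let $y\in\mathfrak p_b$ and $X\in\mathfrak k$. Since $\mathfrak p_b=K_b\cdot\mathfrak a$, we have $b+ty\in K\cdot T$ for small $t$. Write $X=X_1+\dots+X_s$, where each $X_j$ is $K$-conjugate to an element of $\mathfrak m$ or of some $\mathfrak k_{\alpha_i}$. The $\operatorname{ad}X_j$ are locally finite. So
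$$t\longmapsto e^{t\operatorname{ad}X_1}\cdots e^{t\operatorname{ad}X_s}(b+ty)$$
is a smooth curve in $K\cdot T$ with velocity $[X,b]+y$. These vectors fill out $\mathfrak p$, which is dense in $V$. Hence $G\cdot T=\Omega'$.

If $x=kb$ with $b$ dominant, then $(\lambda|b)$ is the largest eigenvalue of $\pi_\lambda(x)$. So $b$ is uniquely determined by $x$ and depends continuously on it. In particular, each orbit meets $\mathfrak a$ in one $W$-orbit.

*Step* 2. The orbits are submanifolds.

Fix a dominant $a\in T$. Let $\Omega_a$ be the set of all $kb$, where $k\in G$, $b\in T$ is dominant, and every simple root vanishing at $b$ vanishes at $a$. This is an open neighborhood of $G\cdot a$.

Let $\lambda\in\Lambda_+$ lie in the same open face of the dominant cone of $\hat{\mathfrak a}$ as $a$. For $x\in\Omega_a$ the largest eigenvalue of $\pi_\lambda(x)$ is simple. If $v(x)$ is a unit eigenvector, then $x\mapsto\mu(v(x))$ is analytic. Its value at $kb$ is $k\lambda$; this is clear for $k\in K$ and follows for $k\in G$ by continuity. These $\lambda$ span the face. Therefore
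$$kb\longmapsto kh\tag{3.2}$$
is a well defined analytic map on $\Omega_a$ for each $h$ in the span of the face.

For $h=a$ it is a retraction of $\Omega_a$ onto $G\cdot a$. The image of an analytic retraction is an analytic submanifold whose tangent space is the range of the differential (cf. [Ca]). The curves of Step 1 show that the differential at $a$ is the identity on $[\mathfrak k,a]$ and vanishes on $\mathfrak p_a$. So the tangent space is the closure of $\bigoplus_{(\alpha|a)\ne0}\mathfrak p_\alpha$, and the normal space is $\mathfrak p_a\supset\mathfrak a$.

The orbit is closed by Corollary 2.2. It is connected since $K\cdot a$ is dense in it, and it is complete since it is homogeneous.

*Step* 3. Regular orbits are isoparametric.

If no restricted root vanishes at $a$, then $\mathfrak p_a=\mathfrak a$, and (3.2) applies to all $h\in\mathfrak a$. Thus $\xi_h(ka)=kh$ is an analytic normal field on $M=G\cdot a$. Its derivative at $a$ in the direction $[X,a]$ is $[X,h]$, which is tangent to $M$. By density and homogeneity, $\xi_h$ is parallel. The operator $S_h=d\xi_h$ is the negative of the shape operator, and
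$$S_h|_{\mathfrak p_\alpha}=\frac{(\alpha|h)}{(\alpha|a)}\operatorname{Id}.\tag{3.3}$$
At $ka$ it is the conjugate of this operator by $k$. So $M$ is isoparametric.

The end point map is $(x,b)\mapsto\xi_b(x)$. Let $b\in T$. Then $b-\varepsilon a\in T$ for some $\varepsilon>0$, so all but finitely many eigenvalues of $S_b$ exceed $\varepsilon$. Hence $S_b$ is Fredholm, and it is singular exactly when $b$ lies on a mirror. □

*Proof of Theorem* B. We first show that every dominant $b\in H^n$ lies in $T$. Since $W$ preserves a lattice, the stabilizer of the timelike vector $b$ is finite. Averaging a point of $T$ over this stabilizer gives a point of $T$ at which every simple root vanishing at $b$ vanishes too. These roots therefore form a diagram of finite type, and $b\in T$.

The set $H\cap\Omega$ is open in $H$ and nonempty. To see that it is closed, let $k_jb_j\to x\in H$ with $k_j\in G$ and $b_j\in\Delta$. By the first part of Lemma 1.3,
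$$d(kb,b')\ge d(b,b')\quad\text{for } b,b'\in\Delta,\ k\in G.\tag{3.4}$$
So the $b_j$ are bounded, and we may assume that $b_j\to b\in\Delta\subset T$. The second part of Lemma 1.3 gives
$$\|k_j\|\le C\big(1+|k_jb_j|+\|k_j\|\,|b-b_j|\big).$$
Hence the $k_j$ are bounded and $k_jb\to x$. Thus $x\in G\cdot b$, and we conclude that $H\subset\Omega$.

By Theorem A the action on $H$ is polar, and by (3.4) its orbit space is $\Delta$. The normal exponential map of a regular orbit is $(ka,b)\mapsto kb$, $b\in H^n$. It is Fredholm by Step 3 above. It is proper over compact subsets of $H^n$ by Proposition 2.1, since these meet only finitely many chambers. Finally, the orbit is full because $W\cdot a$ spans $\mathfrak a$. □

The Morse theory of [T2] also carries over.

COROLLARY 3.1. *Let $a\in T$ be dominant and regular. Then $G\cdot a$ has the homotopy type of a CW complex with one cell for each $w\in W$. The dimension of this cell is the sum of $\dim\mathfrak p_\alpha$ over the positive $\alpha$ with $(\alpha|wa)<0$.*

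*Proof.* The function $f(x)=-(x|a)$ is bounded below on $G\cdot a$ by Lemma 1.3. A point $ka$ is critical if and only if $k^{-1}a\in\mathfrak a$. The stabilizer of $a$ fixes $\mathfrak a$ by (3.2), so the critical points are the $wa$. By (3.3) the Hessian at $wa$ has eigenvalues $(\alpha|a)/(\alpha|wa)$. It is therefore invertible, with the stated index.

Suppose that $f(k_ja)$ is bounded and the gradients tend to zero. Then the $k_j$ are bounded, and the distance from $k_j^{-1}a$ to $\mathfrak a$ tends to zero. So a subsequence of $k_j^{-1}a$ converges, and by Corollary 2.2 a subsequence of $k_j$ converges. This is the Palais–Smale condition, and Morse theory applies ([PT, Ch. 9]). □

## 4. Constructing a Lie algebra from slices

Let $M\subset H\subset V$ be as in Theorem C; now $V$ is an arbitrary Lorentzian Hilbert space. Let $\mathfrak a$ be the normal space of $M$ in $V$ at $p$, and put $a=p\in\mathfrak a$. For $h\in\mathfrak a$ let $\xi_h$ be its parallel extension and $S_h=d\xi_h$. The $S_h$ are commuting self-adjoint operators, and $S_a=\operatorname{Id}$. For a subspace $U\subset\mathfrak a$ put
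$$E_U=\bigcap_{h\perp U}\ker S_h .$$
These spaces are invariant under all $S_h$, and $E_U\cap E_{U'}=E_{U\cap U'}$.

For $b\in H^n$ the operator $S_b$ is Fredholm. Its kernel is a finite sum of common eigenspaces, and $S_{b'}$ is invertible on the orthogonal complement for $b'$ near $b$. So the focal points form a locally finite family of hyperplanes. These hyperplanes and their multiplicities are the same at all points of $M$, because $\dim\ker S_b$ is constant on $M$.

LEMMA 4.1. *Let $b\in H^n$, and let $U$ be spanned by the normals of the focal hyperplanes through $b$. Then $E_U$ is a smooth integrable distribution. Its leaves are compact isoparametric submanifolds of finite dimensional Euclidean spaces, with normal space $U$.*

*Proof.* We have $E_U=\ker d\xi_b$, and $d\xi_b$ has closed range and constant finite nullity. By the rank theorem, $E_U$ is integrable, and the orthogonal complement $\nu_xM\oplus E_U(x)$ of the range is constant along each leaf. The vectors $\xi_h$, $h\perp U$, are also constant along a leaf. Their orthogonal complement in $\nu_xM\oplus E_U(x)$ is Euclidean, since $\xi_b$ is timelike. The leaf is complete and lies in a sphere in a translate of this space. The $\xi_h$, $h\in U$, are its parallel normal fields, and their shape operators have constant eigenvalues. □

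Near each of its points, $\Delta$ is thus a Weyl chamber of a finite dimensional isoparametric submanifold. Number the faces $1,\dots,r$. For a set $J$ of at most three faces, choose $b\in\Delta$ lying on exactly these faces. We denote the resulting distribution by $E_J$ and its leaves, the *slices*, by $L_J(x)$. The normals of the faces in $J$ are linearly independent. If $J$ is disconnected in the diagram, then $L_J$ is the extrinsic product of the slices of its components [T1]. The leaves of $E_i$ are the curvature spheres which define $Q(p)$.

If $J$ is connected and $|J|=3$, then by [Th] and [Da], $L_J(x)$ is a principal orbit of the isotropy representation of a noncompact simple Lie algebra $\mathfrak g_J(x)$. A connected pair is contained in a connected triple, so the same holds for it, with the subalgebra generated by the two simple root spaces and their opposites.

This structure is unique. Indeed, by Simons [S], an irreducible isotropy representation of rank at least 2 is not contained in any larger connected compact group which is nontransitive on the sphere, and its curvature tensor is unique up to a factor. So the slice determines $\mathfrak g_J(x)$ up to a common scaling of the roots.

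In particular, the slices at $p$ prescribe the ratio of the lengths of adjacent simple roots. This ratio is 1 along every bond of a cycle. We can therefore choose inner normals $\alpha_1,\dots,\alpha_r$ of the faces with the prescribed ratios. We scale each $\mathfrak g_J=\mathfrak g_J(p)$ so that its simple roots are the $\alpha_j$, $j\in J$.

Two connected pairs containing $i$ lie in a connected triple. Hence the Euclidean space $\mathfrak g_{\alpha_i}$, and the rank one algebra $\mathfrak g_{\{i\}}$ which it generates together with its opposite, do not depend on $J$. For disconnected $J$, let $\mathfrak g_J$ be the direct sum over the components.

PROPOSITION 4.2. *There is an admissible real form $\mathfrak g$, with the given $\mathfrak a$ and simple roots $\alpha_i$, in which the $\mathfrak g_{\pm\alpha_j}$, $j\in J$, generate $\mathfrak g_J$ whenever $|J|\le3$. The subalgebra $\mathfrak n$ is presented by the generators $\bigoplus\mathfrak g_{\alpha_i}$ and by relations each of which involves at most two indices.*

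*Proof.* *Step* 1. The part of degree $-1,0,1$.

Let $\mathfrak g_1=\bigoplus\mathfrak g_{\alpha_i}$, and let $\mathfrak g_{-1}=\{u^*\mid u\in\mathfrak g_1\}$ be its dual. For $u,w\in\mathfrak g_{\alpha_j}$ we define $[u,w^*]\in\operatorname{End}(\mathfrak g_1)$ by letting it act on $\mathfrak g_{\alpha_k}$ as it does in $\mathfrak g_{\{j,k\}}$. If $u$ and $w$ have different indices, put $[u,w^*]=0$. Let $\mathfrak g_0$ be the span of these endomorphisms, acting on $\mathfrak g_{-1}$ by duality. We claim that
$$[D,[u,w^*]]=[Du,w^*]+[u,Dw^*]\quad\text{for } D\in\mathfrak g_0 .$$
If $D$ comes from the index $i$, $u$ and $w$ have index $j$, and both sides are evaluated on $\mathfrak g_{\alpha_k}$, this is the Jacobi identity of $\mathfrak g_{\{i,j,k\}}$. This proves the claim.

So $\mathfrak g_0$ is a Lie algebra. Since the $\alpha_i$ span $\mathfrak a$, it has the form $\mathfrak a\oplus\mathfrak m$ with $\mathfrak m\subset\bigoplus\mathfrak{so}(\mathfrak g_{\alpha_k})$. The formula $(D|[u,w^*])=(Du|w^*)$ defines an invariant form on $\mathfrak g_0$. It is symmetric because it is so in each $\mathfrak g_{\{i,j\}}$, and it extends the given form on $\mathfrak a$.

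*Step* 2. The whole algebra.

By [K1], the local Lie algebra of Step 1 extends to a graded Lie algebra $\mathfrak f^*\oplus\mathfrak g_0\oplus\mathfrak f$, where $\mathfrak f$ and $\mathfrak f^*$ are free on $\mathfrak g_1$ and $\mathfrak g_{-1}$. Consider the relations which $\mathfrak g_{\alpha_i}$ and $\mathfrak g_{\alpha_j}$ satisfy in $\mathfrak g_{\{i,j\}}$. They form a subspace of $\mathfrak f$, in degrees at least 2, which is stable under $\mathfrak g_0$ and $\mathfrak g_{-1}$. So all these relations generate an ideal contained in degrees at least 2. Let $\mathfrak g$ be the quotient by this ideal and its image under $*$. In $\mathfrak g$, each $\mathfrak g_0+\mathfrak g_{\{i,j\}}$ is a finite dimensional reductive subalgebra.

Choose a Cartan subalgebra of $\mathfrak m$ and a positive system. Consider the simple root vectors of $\mathfrak m_{\mathbb C}$ and the lowest weight vectors of the $\mathfrak m_{\mathbb C}$-modules $(\mathfrak g_{\alpha_i})_{\mathbb C}$. Any two of them are simple root vectors of one of the complexified reductive subalgebras above. Together with their adjoints, they therefore satisfy the Chevalley–Serre relations of a generalized Cartan matrix, which is symmetrized by the form of Step 1. They also generate $\mathfrak g_{\mathbb C}$.

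The diagram of $\Delta$ is connected, and $\mathfrak g_J$ is simple for connected $J$. So conjugation permutes the components of this matrix transitively. They are of indefinite type, because the real span of the coroots contains timelike vectors.

By the Gabber–Kac theorem ([K2, Th. 9.11]), $\mathfrak g_{\mathbb C}$ is a quotient of the derived Kac–Moody algebra. The kernel is the center, since the components are simple modulo their centers and $\mathfrak g_0$ acts faithfully on $\mathfrak g_1$. The assertion about $\mathfrak g_J$ follows from Serre's theorem. The point $a$ and generic points of the faces of $\Delta$ show that $\mathfrak g$ is admissible. □

## 5. Proof of Theorem C

In [HL, Prop. 3.1], an isoparametric submanifold is determined by its slices over lines in the normal space, including infinite dimensional ones. In our situation only the finite dimensional slices are known, and we show that they suffice.

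For $|J|\le3$ we identify $\mathfrak a\oplus E_J(p)$ with the subspace $\mathfrak p_J=\mathfrak a+(\mathfrak p\cap\mathfrak g_J)$ of $\mathfrak p$. Let $P\to M$ be the bundle of frames $\varphi=(\varphi_1,\dots,\varphi_r)$, where $\varphi_k:E_k(p)\to E_k(x)$ is a linear isometry. The bundles $E_k$ carry the connections induced from $M$.

For $u\in\mathfrak g_{\alpha_i}$ put $X_u=u-u^*$. We define a vector field $\tilde u$ on $P$ by two conditions. It projects to $\varphi_i([X_u,a])$, and the covariant derivative of $\varphi_k$ along it is $\varphi_k\circ B_k$, where $B_k$ is the compression of $\operatorname{ad}X_u$ to $E_k(p)$.

Call a frame at $x$ *adapted to $J$* if the maps $h\mapsto\xi_h(x)$ and $\varphi_j$, $j\in J$, extend to a linear isometry $f_J$ of $\mathfrak p_J$ which carries $L_J(p)$ onto $L_J(x)$. Let $P_0$ be the set of frames adapted to all pairs. It contains the identity frame $\varphi^0$ at $p$.

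LEMMA 5.1. *The flows of the fields $\tilde u$ preserve $P_0$. If $u\in\mathfrak g_{\alpha_i}$ and $i\in J$, then along the flow $f_J$ is replaced by $f_J\circ e^{t\operatorname{ad}X_u}$.*

*Proof.* A frame in $P_0$ is adapted to every triple $J$. If $J$ is disconnected, this is because the slice is a product. If $J$ is connected, the uniqueness in Section 4 shows that the frame identifies the operators $[u,w^*]$ on the simple root spaces of $\mathfrak g_J(p)$ and of $\mathfrak g_J(x)$. These operators determine a simple graded algebra [K1]. So the frame extends to an isomorphism of the two algebras.

For $i\in J$, the isometries $f_J\circ e^{t\operatorname{ad}X_u}$ carry $L_J(p)$ onto $L_J(x)$. Their restrictions to the $E_j(p)$, $j\in J$, solve the differential equation which defines $\tilde u$. Since every pair lies with $i$ in a set of at most three faces, the lemma follows. □

Let $\mathcal F$ be the space of restrictions to $P_0$ of smooth maps $P\to V$. By the lemma, the fields $\tilde u$ act on $\mathcal F$. The assignments $u\mapsto\tilde u$, $u\mapsto X_u$ and the identity of $\mathfrak g_1$ extend to homomorphisms from the free Lie algebra $\mathfrak f$ to the vector fields on $P$, to $\mathfrak k$ and to $\mathfrak n$. We write the last one as $u\mapsto\bar u$.

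From now on we grade $\mathfrak f$, $\mathfrak n$ and $\mathfrak p$ by multidegrees $\beta=\sum\beta_i\alpha_i\in\mathbb Z^r$, and we use the same letter for the corresponding vector of $\mathfrak a$. We identify $\mathfrak n_\beta$ with $\mathfrak p_\beta$ by $y\mapsto y+y^*$. The *height* of $\beta$ is $\sum\beta_i$, and $\mathfrak a$ has height 0. By (3.1), each $u\in\mathfrak f_\beta$ can be changed by terms of lower height to an element $u'$ with
$$X_{u'}\in\bar u-\bar u^*+\mathfrak m.\tag{5.1}$$

PROPOSITION 5.2. *There is a linear map $\Xi:\mathfrak p\to\mathcal F$ with $\Xi h=\xi_h$ for $h\in\mathfrak a$ and*
$$\tilde u\,(\Xi y)=\Xi[X_u,y]\quad\text{for all }u\in\mathfrak f,\ y\in\mathfrak p.\tag{5.2}$$
*It maps $\mathfrak p_\beta$ to functions with values in $E_{\mathbb R\beta}$.*

*Proof.* Suppose that $\Xi$ is defined in heights at most $l$, and that (5.2) holds when the heights of $u$ and $y$ add up to at most $l$. For $l=0$ there is nothing to prove.

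For any vector field $Y$ on $P$ we have $Y\xi_h=S_hY_M$, where $Y_M$ is its projection to $M$. If $u\in\mathfrak f_\gamma$ has height at most $l$, then (5.1) and (5.2) give
$$\tilde u'\xi_h=-(\gamma|h)\,\Xi\bar u .\tag{5.3}$$
Comparing this with the case $h=a$, we see that $\Xi\mathfrak p_\gamma$ has values in $E_{\mathbb R\gamma}$.

When the heights of $u$ and $y$ add up to at most $l+1$, put
$$c(u,y)=\tilde u(\Xi y)-\Xi\big([X_u,y]_{\le l}\big),$$
where the subscript denotes the part of height at most $l$. This vanishes if the sum of the heights is at most $l$, so only leading terms matter. We may therefore regard $y$ as an element of $\mathfrak a\oplus\mathfrak n$. Since $\tilde u$ and $X_u$ depend homomorphically on $u$,
$$c([u,w],y)=c(u,[\bar w,y])-c(w,[\bar u,y]).\tag{5.4}$$
Fix a multidegree $\beta$ of height $l+1$, and consider only arguments whose degrees add up to $\beta$. We have to define $\Xi$ on $\mathfrak n_\beta$ so that $c(u,y)=\Xi[\bar u,y]$.

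Suppose first that $\beta$ involves only indices from a pair $J$. By Lemma 5.1, the map $y\mapsto f_Jy$ satisfies (5.2) on $\mathfrak p_J$ for the generators with index in $J$. It agrees with $\Xi$ in heights at most $l$, because both are determined by iterated derivatives of the $\xi_h$. So it provides the extension.

Now let $\beta$ involve at least three indices. Evaluation at a generic point of the $i^{\rm th}$ face shows that $\beta$ is not proportional to $\alpha_i$. Let $\Pi_i$ be the plane spanned by $\alpha_i$ and $\beta$. Put
$$s(u,w)=c(u,\bar w)+c(w,\bar u),$$
extended by zero to all other pairs of degrees. Taking $y=\bar u$ in (5.4) gives $s([u,w],u)=0$. By polarization, $s$ is an invariant symmetric bilinear map on $\mathfrak f$. We will show that $s=0$.

*Step* 1. If $u\in\mathfrak g_{\alpha_i}$, then $s(u,w)$ has values in $E_{\Pi_i}$.

Let $w$ have degree $\gamma=\beta-\alpha_i$. Put $X=\tilde u$, $Y=\tilde w'$, $x=\Xi u$ and $y=\Xi\bar w$. By (5.3), the projection $Z$ of $[X,Y]$ to $M$ satisfies
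$$S_hZ=-(\gamma|h)\,Xy+(\alpha_i|h)\,Yx .$$
Taking $h\perp\Pi_i$ shows that $Z\in E_{\Pi_i}$. Since $\alpha_i$ and $\gamma$ are independent, $Xy$ and $Yx$ are both of the form $S_hZ$. So they lie in $E_{\Pi_i}$ too. Finally, $s(u,w)$ differs from $Xy+Yx$ by an element of $\Xi(\mathfrak p_{\gamma-\alpha_i}+\mathfrak p_{\alpha_i})$, which also has values in $E_{\Pi_i}$.

*Step* 2. $s$ has values in $E_{\mathbb R\beta}$.

Let $i$ occur in $\beta$, and reduce $s$ modulo $E_{\Pi_i}$. The radical of the resulting invariant form is an ideal, and by Step 1 it contains $\mathfrak g_{\alpha_i}$. Of two arguments whose degrees add up to $\beta$, one involves the index $i$ and so lies in this ideal. Hence all values of $s$ lie in $E_{\Pi_i}$.

Any three of the $\alpha_i$ are linearly independent. So the planes $\Pi_i$, for $i$ occurring in $\beta$, are not all equal, and their intersection is $\mathbb R\beta$.

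*Step* 3. $s=0$.

For $u\in\mathfrak f_\alpha$ and $w\in\mathfrak f_\gamma$ with $\alpha+\gamma=\beta$, formula (5.4) gives
$$c([u,w],h)=-(\gamma|h)\,c(u,\bar w)+(\alpha|h)\,c(w,\bar u).\tag{5.5}$$
Take $\alpha=\alpha_i$, and choose $h\perp\beta$ with $(\alpha_i|h)=1$. The right side is then $s(u,w)$, which lies in $E_{\mathbb R\beta}\subset\ker S_h$.

For the left side put $z=[u,w]$. By (5.1) we have $[X_{z'},h]=0$. Therefore $c(z,h)=c(z',h)=\tilde z'\xi_h$, which lies in the range of $S_h$. Since $S_h$ is self-adjoint, $s(u,w)=0$. Thus the radical of $s$ contains the generators of $\mathfrak f$, and $s=0$.

*Step* 4. Definition of $\Xi$ on $\mathfrak n_\beta$.

Put $\psi(z)=-c(z,a)/(\beta|a)$ for $z\in\mathfrak f_\beta$. Since $s=0$, formula (5.5) gives
$$c(u,\bar w)=\psi([u,w]),\qquad c(z,h)=-(\beta|h)\,\psi(z).$$
By Proposition 4.2, the kernel of $\mathfrak f_\beta\to\mathfrak n_\beta$ is spanned by brackets $[u,w]$ with $\bar w=0$. So $\psi$ descends to $\mathfrak n_\beta$. We set $\Xi=\psi$ there, and the induction is complete. □

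*Proof of Theorem* C. The functions in $\Xi\mathfrak p_\beta$ are tangent to $M$. Hence $(\Xi y|\Xi y')=(y|y')$ whenever $y'\in\mathfrak a$. If this identity holds for some $y'$ and all $y$, we can differentiate it along $\tilde u$. By (5.2) it then holds for $[X_u,y']$ and all $y$. So it holds on all of $\mathfrak p$.

Therefore evaluation of $\Xi$ at $\varphi^0$ extends to an isometric embedding $\Xi_0$ of the completion of $\mathfrak p$ onto a closed subspace of $V$.

Let $u\in\mathfrak g_{\alpha_i}$. Since $\operatorname{ad}X_u$ is locally finite, (5.2) is a finite system of linear differential equations along each integral curve $\varphi(t)$ of $\tilde u$. It gives
$$(\Xi y)(\varphi(t))=\big(\Xi\,e^{t\operatorname{ad}X_u}y\big)(\varphi(0)).$$
The base point of a frame is the value of $\Xi a$. Compositions of these flows are transitive on the curvature spheres. The group of $\mathfrak m$ fixes $a$ and normalizes each $\mathfrak k_{\alpha_i}$. Hence $Q(p)=\Xi_0(K\cdot a)$, and by Theorem A,
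$$\overline{Q(p)}=\Xi_0(G\cdot a).$$

If $Q(p)$ spans a dense subspace of $V$, then $\Xi_0$ is surjective. In that case $\Xi_0(G\cdot a)$ is a closed submanifold contained in $M$, with the same codimension. Since $M$ is connected, the two are equal. □
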